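# Asymptotic dimension of products and the Bockstein problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far Bockstein's theory of products extends to asymptotic dimension. For spaces of bounded geometry and finite asymptotic dimension, $\operatorname{asdim}(X\times Y)$ is $\beta$ or $\beta+1$, where $\beta$ is the largest sum of the cohomological dimensions of $X$ and $Y$ over a prime field. It is $\beta$ unless this maximum is attained over $\mathbf Q$. We then prove that no countable family of Borel coarse invariants of the factors decides between the two values. The examples come from unimodular lattices with large minimum. One of them satisfies $\operatorname{asdim}(X\times X)=\operatorname{asdim}X=2$.

## §0 Introduction

Gromov introduced asymptotic dimension [Gr] as a large scale counterpart of covering dimension. Both invariants are subadditive under products, and for both the inequality can be strict. For finite-dimensional compacta the dimension of a product is completely understood. Bockstein [Bo] found countably many coefficient groups whose cohomological dimensions for $X$ and for $Y$ determine $\dim(X\times Y)$. One can use countably many test spaces instead (see [Dr2]). A well-known consequence is that the square of an $n$-dimensional compactum has dimension $2n$ or $2n-1$.

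Dranishnikov [Dr1] gave a cohomological description of finite asymptotic dimension and expressed the hope that it would lead to an analog of Bockstein's theory. He also constructed a space of bounded geometry with $\operatorname{asdim}(X\times\mathbf R)=\operatorname{asdim}X=2$. Such a space cannot exist for the asymptotic Assouad–Nagata dimension under the hypotheses of [DS]. For products of hyperbolic groups, the work of Buyalo and Lebedeva [BL], [Le] reduces the problem to the classical one for their boundaries.

We settle the question for spaces of bounded geometry. In §2 we define cohomological dimensions $d_\Lambda$ by means of controlled chain maps, in the spirit of [KK] and [Ma]. In §3 we compare them with asymptotic dimension, building on the use of obstruction theory in [Dr1]. This gives the positive half of the answer (§4). If $X$ and $Y$ have finite asymptotic dimension and
$$\beta=\max\{d_F(X)+d_F(Y)\mid F=\mathbf Q,\ \mathbf Z_2,\ \mathbf Z_3,\ \mathbf Z_5,\dots\},$$
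then $\beta\le\operatorname{asdim}(X\times Y)\le\beta+1$. The value $\beta+1$ is possible only if the maximum is attained over $\mathbf Q$. The groups $\mathbf Z_{p^\infty}$ and $\mathbf Z_{(p)}$ of the classical theory play no part.

Our main result is that this cannot be completed to an exact formula. To every $A\subset\mathbf N$ we assign a space $X_A$ of bounded geometry, whose coarse type does not change when $A$ is changed on a finite set (§5). All these spaces have asymptotic dimension two, and all their dimensions $d_F$ equal one. Nevertheless (§6),
$$\operatorname{asdim}(X_A\times X_B)=\begin{cases}2&\text{if }A\cap B\text{ is infinite,}\\ 3&\text{if }A\cap B\text{ is finite.}\end{cases}$$
It follows that no countable family of Borel coarse invariants determines the asymptotic dimension of products. In particular, no countable family of test spaces does. It also follows that a space can have the same positive asymptotic dimension as its square, which never happens for finite-dimensional compacta.

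The spaces $X_A$ are built by the iterated replacement of triangles used in [Dr1, §§5–6]. What is new is the block that replaces a triangle. It encodes a lattice with no short vectors whose tensor square has an unexpectedly short vector. Such lattices come from the Conway–Thompson theorem, as Steinberg observed [MH, Ch. II, §9].

The results of §4 apply to finitely generated groups, but our examples are not groups. We leave open whether a finitely generated group can have the same finite positive asymptotic dimension as its square.

## §1 Preliminaries

A *space* is a nonempty metric space in which, for every $r$, the balls of radius $r$ have uniformly bounded finite cardinality. Every proper metric space of bounded geometry is coarsely equivalent to such a space. Products carry the maximum metric. A set or tuple is *$r$-small* if its diameter is at most $r$.

**Asymptotic dimension.** Each of the following conditions is equivalent to $\operatorname{asdim}X\le n$ (see [BD]).

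(a) For every $L$, the space is covered by $n+1$ uniformly bounded $L$-disjoint families.

(b) For every $r$ there is a uniformly bounded cover such that each $r$-small set meets at most $n+1$ of its members.

(c) For all $r,\epsilon>0$ there is a map $p$ from $X$ to a simplicial complex $P$ of dimension at most $n$ with two properties. The sets $\{x\mid p_v(x)>0\}$ are uniformly bounded, where $p_v$ are the barycentric coordinates. Each $r$-small set is mapped into a single simplex, with image of $\ell_1$-diameter at most $\epsilon$.

In (c) we choose a point $y_v$ with $p_v(y_v)>0$ for each vertex $v$. After discarding unnecessary simplices, the sets $\{y_v\mid v\in\sigma\}$ are uniformly bounded as $\sigma$ runs over the simplices of $P$. We also use the inequality $\operatorname{asdim}(X\times Y)\le\operatorname{asdim}X+\operatorname{asdim}Y$.

**Controlled chain maps.** Let $\Lambda$ be $\mathbf Z$ or a field. Let $C_k(X;\Lambda)$ be the free module on all tuples $(x_0,\dots,x_k)$, with the usual boundary. The $r$-small tuples span a subcomplex $C^r_*(X;\Lambda)$. On $C_0$ the symbol $\partial$ denotes the augmentation, and all chain maps are assumed to preserve it. Real chains carry the $\ell_1$-norm and homomorphisms carry the operator norm.

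A homomorphism has *propagation* at most $R$ if it takes $(x_0,\dots,x_k)$ to a combination of tuples in the $R$-ball about $x_0$. It is *controlled* if it has finite propagation in each degree. It is *tame* if, in addition, its matrix entries take finitely many values in each degree. Sums and compositions of tame maps are tame. Tame real maps have finite norm in each degree.

We use the same terms for $C_*(X)\otimes C_*(Y)$, whose basis elements are located in $X\times Y$. The Alexander–Whitney map $AW$ and the shuffle map $EZ$ are tame chain maps between this complex and $C_*(X\times Y)$. They preserve $r$-smallness, and their norms are bounded in terms of the degree alone.

**Proposition 1.1.** *Any two controlled chain maps $C^r_*(X)\to C_*(X)$ are joined by a controlled chain homotopy, which is tame if both maps are. The same holds for maps $C^r_*(X)\otimes C^r_*(Y)\to C_*(X)\otimes C_*(Y)$.*

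*Proof.* Let $\phi,\phi'$ be the maps, and define $h$ by induction on the degree. For a basis element $\sigma$, the chain $\phi\sigma-\phi'\sigma-h\partial\sigma$ is a cycle in a ball about $\sigma$ whose radius depends only on the degree. Let $h\sigma$ be its cone from the center. For a tensor product, use the contraction built from the two cones. ∎

**Chain maps to a nerve.** Let $p:X\to P$ be as in (c). For each $x$ choose a vertex $u(x)$ at which $p(x)$ has a positive coordinate. Regard the oriented simplicial chains of $P$ as elements of the exterior algebra on its vertices. On $r$-small tuples put
$$u_\#(x_0,\dots,x_k)=u(x_0)\wedge\dots\wedge u(x_k),\qquad p_\#(x_0,\dots,x_k)=p(x_0)\wedge\dots\wedge p(x_k),$$
$$\Pi(x_0,\dots,x_k)=\sum_{i}(-1)^i\,u(x_0)\wedge\dots\wedge u(x_i)\wedge p(x_i)\wedge\dots\wedge p(x_k).$$
Then $u_\#$ is an integral chain map, $p_\#$ is a real chain map, and the prism identity gives
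$$p_\#-u_\#=\partial\Pi+\Pi\partial .\tag{1}$$
Subtracting $p(x_0)$ from the other factors shows that
$$\|p_\#\|\le\epsilon^k\quad\text{in degree }k.\tag{2}$$
Finally, order the vertices of $P$ and send $[v_0<\dots<v_k]$ to $(y_{v_0},\dots,y_{v_k})$. This defines a chain map $j:C_*(P)\to C_*(X)$ of norm one.

## §2 Definition of $d_\Lambda$

DEFINITION. *An $m$-compression over $\Lambda$ at scale $r$ is a controlled chain map $C^r_*(X;\Lambda)\to C_*(X;\Lambda)$ that vanishes in degrees greater than $m$. We write $d_\Lambda(X)$ for the least $m\ge0$ such that $m$-compressions exist at all scales, and $d(X)=d_{\mathbf Z}(X)$.*

Change of coefficients and the maps $ju_\#$ show that
$$d_\Lambda(X)\le d(X)\le\operatorname{asdim}X .$$

**Proposition 2.1.** *For fixed $m$ and $r$ the following are equivalent.*

1. *There is an $m$-compression at scale $r$.*
2. *There are controlled maps $h,h'$ with $1=\partial h+h'\partial$ on $C^r_{m+1}$.*
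3. *There is a controlled map $w:C^r_m\to C_m$ with $\partial w=\partial$, and $w\partial=0$ on $C^r_{m+1}$.*

*The same equivalence holds for tame maps.*

*Proof.* Proposition 1.1 gives (1)⇒(2). For (2)⇒(3) take $w=1-\partial h'$. For (3)⇒(1) take the inclusion in degrees below $m$, the map $w$ in degree $m$, and zero above. ∎

For $m=0$, condition (3) gives $w(x)=w(y)$ whenever $x$ and $y$ are at distance at most $r$. Thus $d_\Lambda(X)=0$ implies $\operatorname{asdim}X=0$.

**Proposition 2.2.** *If $\operatorname{asdim}X<\infty$ and $d_\Lambda(X)\le m$, then tame $m$-compressions exist at all scales.*

*Proof.* Let $n=\operatorname{asdim}X$ and fix $r$. Put $\rho_0=0$. For $c=0,\dots,n$, put $r_c=2(\rho_c+r)$. Choose a map as in Proposition 2.1(3) at scale $r_c$, with propagation at most $R_c$, where $R_c\ge r_c$. Put $\rho_{c+1}=\rho_c+R_c$.

By (a) there are uniformly bounded families $\mathcal U_0,\dots,\mathcal U_n$, each consisting of disjoint sets, such that every ball of radius $\rho_n+r$ lies in a member of one of them. For $U\in\mathcal U_c$ we want a map $w_U$ of propagation at most $R_c$, defined on the $r_c$-small $m$-tuples with first point in $U$. It should satisfy $\partial w_U=\partial$, and $w_U\partial\sigma=0$ for all $r_c$-small $(m+1)$-tuples $\sigma$ in $U$.

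The chosen global map restricts to a solution of this finite linear system. Up to renaming points, only finitely many such systems occur. We use the same solution for systems of the same type.

Define $w_c$ to be $w_U$ on tuples with first point in some $U\in\mathcal U_c$, and the identity on all other $r_c$-small tuples. Then $w=w_n\cdots w_0$ is tame and $\partial w=\partial$.

Let $\sigma$ be an $r$-small $(m+1)$-tuple. Choose $U\in\mathcal U_c$ containing the ball of radius $\rho_n+r$ about its first point. The chain $w_{c-1}\cdots w_0\partial\sigma$ is a cycle in the concentric ball of radius $\rho_c+r$. It therefore bounds an $r_c$-small chain in $U$, and $w_c$ kills it. Hence $w\partial=0$. ∎

The *prime fields* are $\mathbf Q$ and the fields $\mathbf Z_p=\mathbf Z/p\mathbf Z$.

**Proposition 2.3.** *If $\operatorname{asdim}X<\infty$, then $d(X)=\max_F d_F(X)$, where $F$ runs over the prime fields.*

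*Proof.* Suppose $d_F(X)\le m$ for all $F$, and fix $r$. Let $Z_m$ be the group of integral $m$-cycles. Call a controlled map $v:C^\rho_{m+1}(X;\mathbf Z)\to Z_m$ with $v\partial=0$ a *test cocycle at scale $\rho$*. The map $\partial$ is one at every scale. It suffices to show that $\partial=t\partial$ on $C^r_{m+1}$ for a controlled $t:C^r_m\to Z_m$, since then $w=1-t$ satisfies Proposition 2.1(3).

Over $\mathbf Q$, Propositions 2.1 and 2.2 give a tame solution of $1=\partial h+h'\partial$ on $C^r_{m+1}$. Let $N$ be a common denominator of its entries. For a sufficiently large $\rho_0\ge r$, every test cocycle $v$ at scale $\rho_0$ satisfies
$$Nv=\bigl(v\circ Nh'\bigr)\partial\quad\text{on }C^r_{m+1}.\tag{3}$$

Now let $p$ be a prime and $\rho$ any scale. Lifting a solution over $\mathbf Z_p$ gives controlled integral maps with $1=\partial h_p+h_p'\partial+pE$ on $C^\rho_{m+1}$. So a test cocycle $v$ at a sufficiently large scale satisfies
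$$v=(vh_p')\partial+p\,vE\quad\text{at scale }\rho .$$
Since $Z_m$ is torsion free, $vE$ is again a test cocycle.

Apply this successively to the prime factors of $N$, starting with $\partial$ at a large enough scale. We get $\partial=t'\partial+Nv$ at scale $\rho_0$, where $v$ is a test cocycle and $t'$ is controlled with values in $Z_m$. Now (3) completes the proof. ∎

## §3 Connection between $d$ and $\operatorname{asdim}$

DEFINITION. *An integral $m$-compression $\phi$ is $\epsilon$-short if it is tame and*
$$\phi_m=\psi+H\partial$$
*for some controlled real maps $\psi:C^r_m\to C_m$ and $H:C^r_{m-1}\to C_m$ with $\|\psi\|\le\epsilon$.*

**Proposition 3.1.** *If $m\ge1$ and $\operatorname{asdim}X\le m$, then $\epsilon$-short $m$-compressions exist at all scales, for every $\epsilon>0$.*

*Proof.* We may assume $\epsilon\le1$. Take $p$ as in (c), and put $\phi=ju_\#$ and $\psi=jp_\#$. Since $\dim P\le m$, the map $\Pi$ vanishes in degree $m$. So (1) gives $\phi_m=\psi-j\Pi\partial$, and (2) gives $\|\psi\|\le\epsilon$. ∎

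For the converse we need obstruction theory with bounds, as in [Dr1, §3]. Let $\Delta^M$ have vertices $0,\dots,M$, and let $\mu$ be the $(M-1)$-cochain dual to the face $[1,\dots,M]$. Note that $\delta\mu$ vanishes on every proper face.

**Proposition 3.2.** *For $M\ge2$ and $b>0$ there is a constant $C$ with the following property. Let $P$ be a simplicial complex of dimension at most $M$, let $u:P\to\Delta^M$ be simplicial, and let $P_0$ be a subcomplex with $u(P_0)\subset\partial\Delta^M$. Suppose that an integral cocycle $\tilde a$ on $P$ agrees with $u^*\mu$ on $P_0$ and satisfies $|\tilde a|\le b$. Then $u|_{P_0}$ extends to a map $g:P\to\partial\Delta^M$ that is $C$-Lipschitz on every simplex.*

*Proof.* Keep $u$ on $P_0$ and on the $(M-2)$-skeleton. On each remaining $(M-1)$-simplex $\tau$, change $u$ relative to $\partial\tau$ by $\tilde a(\tau)-u^*\mu(\tau)$ times the generator of $\pi_{M-1}(\partial\Delta^M)$. The new map has degree $\delta\tilde a(\sigma)=0$ on the boundary of each $M$-simplex $\sigma$, so it extends over $\sigma$.

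Order the vertices of $P$. Each of these local problems is then determined by finitely many vertex labels and integers of absolute value at most $b$. So only finitely many problems occur, and we use a fixed Lipschitz solution for each. ∎

**Lemma 3.3.** *Let $M\ge2$. Suppose that $\operatorname{asdim}X\le M$ and that $X$ has $1$-short $(M-1)$-compressions at all scales. Then $\operatorname{asdim}X\le M-1$.*

*Proof.* Put $k=M-1$ and fix $r$. Let $C$ be the constant of Proposition 3.2 for $b=(M+1)^2$. Take $p:X\to P$ as in (c), with $\dim P\le M$ and $\epsilon<1/(C(M+1))$. Choose $D$ so that $j$ takes values in $C^D_*$, and so that $x$ is within $D$ of $y_v$ whenever $p_v(x)>0$.

Let $\phi$ be a $1$-short $k$-compression at scale $D$, with $\phi_k=\psi+H\partial$. Let $h$ be a tame homotopy with $1-\phi=\partial h+h\partial$. Let $R\ge D$ bound the propagation of $\phi,\psi,H,h$ in degrees at most $k$. For a $k$-cochain $c$ on $X$ put
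$$Tc=c-h^*\delta c=\phi^*c+\delta h^*c .$$
Both $\phi^*c$ and $Tc$ are cocycles on $C^D_*$, because $\phi_{k+1}=0$.

*A map to a simplex.* Let $L>4(R+D)+r$, to be enlarged below. Cover $X$ by uniformly bounded $3L$-disjoint families $\mathcal U_0,\dots,\mathcal U_M$. Put
$$f_i(x)=\max\Bigl\{0,\ 1-\tfrac1L\operatorname{dist}\bigl(x,\textstyle\bigcup\mathcal U_i\bigr)\Bigr\}.$$
Choose an index $u(x)$ with $f_{u(x)}(x)=1$. Let $q(x)\in\Delta^M$ have coordinates proportional to $\max\{0,f_i(x)-\frac12\}$.

Form $u_\#$, $q_\#$ and $\Pi$ as in §1. They are now defined on all tuples. Put
$$a=\mu u_\#,\qquad \omega=\mu q_\#,\qquad \theta=\mu\Pi,\qquad \eta=a+\delta\theta-\omega ,$$
where $\theta$ has degree $k-1$. Then $|\theta|\le k$.

The Lipschitz constant of $q$ tends to zero as $L\to\infty$. By (2), $\omega$ tends to zero uniformly on tuples of bounded diameter. Since $h$ has finite norm, we can fix $L$ so that $|T\omega|\le1$ on $C^D_k$.

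Let $A=\{x\mid\min_if_i(x)\le\frac14\}$. On the ball of radius $R+D$ about a point of $A$, some $f_i$ is at most $\frac12$. So $u$ and $q$ map this ball into a common proper face of $\Delta^M$. By (1), both $\delta a$ and $\eta$ vanish on tuples in this ball.

*A bounded cocycle.* Write $\eta=\eta'+\eta''$, where $\eta'=\lfloor\eta\rfloor$. Put $\xi=h^*\eta+H^*\eta''$ and
$$\tilde a=Ta-\phi^*\eta'-\delta\lfloor\xi\rfloor .$$
This is an integral cocycle on $C^D_*$. By the preceding paragraph, it agrees with $a$ on the $D$-small tuples in $A$.

We have $Ta=T\omega-\delta\theta+\phi^*\eta+\delta h^*\eta$ and $\phi^*\eta''=\psi^*\eta''+\delta H^*\eta''$. Therefore
$$\tilde a=T\omega-\delta\theta+\psi^*\eta''+\delta(\xi-\lfloor\xi\rfloor),$$
and
$$|\tilde a|\le1+k(k+1)+1+(k+1)\le(M+1)^2 .$$

*The new cover.* Let $P_0\subset P$ be the full subcomplex on the vertices $v$ with $y_v\in A$. The labeling $v\mapsto u(y_v)$ takes $P_0$ into $\partial\Delta^M$. Apply Proposition 3.2 to this labeling and to $j^*\tilde a$, and put $G=gp:X\to\partial\Delta^M$. Each coordinate $G_i$ varies by less than $1/(M+1)$ on $r$-small sets.

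Suppose $f_i(x)=0$. Then every $y_v$ with $p_v(x)>0$ lies in $A$ and has $u(y_v)\ne i$. Hence $G_i(x)=0$. It follows that the sets
$$\{x\mid \operatorname{dist}(x,U)<L,\ \ G_i(x)\ge1/(M+1)\},\qquad U\in\mathcal U_i,\quad 0\le i\le M,$$
form a uniformly bounded cover of $X$.

An $r$-small set meets at most one of these sets for each $i$. At any one of its points some coordinate $G_i$ vanishes, and for that $i$ it meets none. So (b) holds with $n=M-1$. ∎

**Theorem 3.4.** *Suppose $\operatorname{asdim}X<\infty$.*

1. *For $m\ge1$, $\operatorname{asdim}X\le m$ if and only if $1$-short $m$-compressions exist at all scales.*
2. *$d(X)\le\operatorname{asdim}X\le d(X)+1$.*
3. *If $d_{\mathbf Q}(X)<d(X)$, then $\operatorname{asdim}X=d(X)$.*

*Proof.* A tame integral $m$-compression is a $0$-short $k$-compression for every $k>m$. So (1) follows from Proposition 3.1 and repeated use of Lemma 3.3. Statement (2) follows from (1) and Proposition 2.2.

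For (3) put $m=d(X)$ and fix $r$. Over $\mathbf Q$ we have $1=\partial h+h'\partial$ on $C^r_m$. Take a tame integral $m$-compression $\phi$ at a scale large enough for $\phi h$ and $\phi h'$ to be defined. Since $\phi_m\partial=0$, we get $\phi_m=(\phi_mh')\partial$ on $C^r_m$. Thus $\phi$ is $0$-short at scale $r$. ∎

## §4 The dimension of a product

**Proposition 4.1.** *If $F$ is a field and $d_F(X),d_F(Y)<\infty$, then $d_F(X\times Y)=d_F(X)+d_F(Y)$.*

*Proof.* Put $a=d_F(X)$ and $b=d_F(Y)$. If $\phi$ is an $a$-compression of $X$ and $\phi'$ is a $b$-compression of $Y$, then $EZ\circ(\phi\otimes\phi')\circ AW$ is an $(a+b)$-compression of $X\times Y$.

For the lower bound we may assume $a+b\ge1$. There is $r$ such that the equation $1=\partial h+h'\partial$ has no controlled solution on $C^r_a(X;F)$ and none on $C^r_b(Y;F)$. In positive degree this follows from Proposition 2.1. In degree zero we put $h'=0$, and it follows from the augmentation.

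Suppose that $X\times Y$ has an $(a+b-1)$-compression at scale $r$. Compose it with $EZ$ and $AW$ and apply Proposition 1.1. We obtain a map $K$, of some propagation $R$, such that
$$1=\partial K+K\partial\quad\text{on }C^r_a(X)\otimes C^r_b(Y).\tag{4}$$

Consider the equation $1=\partial h+h'\partial$ on $C^r_b(Y)$, with propagation at most $R$. It is an inconsistent linear system over $F$ in which every equation involves finitely many unknowns. So some finite subsystem is inconsistent. Hence there is a finite linear combination $\tau$ of matrix entries with $\tau(1)=1$ that vanishes on all maps $\partial h+h'\partial$ with $h,h'$ of propagation at most $R$.

Take the component of (4) with values in $C_a(X)\otimes C_b(Y)$, and apply $\tau$ in the second factor. The two terms containing $1\otimes\partial$ vanish. The two terms containing $\partial\otimes1$ give a controlled solution of $1=\partial h+h'\partial$ on $C^r_a(X)$. This is a contradiction. ∎

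**Theorem 4.2.** *Let $X$ and $Y$ have finite asymptotic dimension, and put $\beta=\max_F(d_F(X)+d_F(Y))$, where $F$ runs over the prime fields. Then $d(X\times Y)=\beta$, and the following hold.*

1. *$\beta\le\operatorname{asdim}(X\times Y)\le\beta+1$.*
2. *If $d_{\mathbf Q}(X)+d_{\mathbf Q}(Y)<\beta$, then $\operatorname{asdim}(X\times Y)=\beta$.*
3. *If $\operatorname{asdim}Y\ge1$, then $\operatorname{asdim}(X\times Y)\le d(X)+\operatorname{asdim}Y$.*

*Proof.* Everything except (3) follows from Propositions 2.3 and 4.1 and Theorem 3.4.

For (3), put $a=d(X)$ and $b=\operatorname{asdim}Y$, and fix a scale. Take a tame integral $a$-compression $\phi$ of $X$. Then take an $\epsilon$-short $b$-compression $\phi'$ of $Y$, with $\phi'_b=\psi'+H'\partial$. Since $\phi_a\partial=0$, in total degree $a+b$ we have
$$\phi\otimes\phi'=\phi_a\otimes\psi'\pm(\phi_a\otimes H')\partial .$$
For small $\epsilon$ the compression $EZ\circ(\phi\otimes\phi')\circ AW$ is therefore $1$-short. Apply Theorem 3.4(1). ∎

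## §5 A construction of large complexes from lattices

The idea is to put into every triangle a block containing many short loops, indexed by the vectors in a ball of a lattice. Every nonzero integral functional on the lattice is large on one of these loops. This forces the asymptotic dimension up from one to two. However, one integral bilinear form is small on all pairs of loops. It removes the obstruction from a product whenever the two factors contain the same block at the same scale.

**Lattices.** We use the following consequence of the Conway–Thompson theorem [MH, Ch. II, Theorem 9.5]: *there are positive definite unimodular integral lattices whose shortest nonzero vector is arbitrarily long.*

**Proposition 5.1.** *For every $\lambda\ge1$ there are a Euclidean lattice $H$ of rank at least two, a vector $e\in H$, an integral bilinear form $\Gamma$ on $H$, and a number $R_0\ge|e|$ with the following properties.*

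1. *$\Gamma(e,e)=1$, and $|\Gamma(z,z')|\le|z||z'|$ for all $z,z'$.*
2. *For $R\ge R_0$ the set $B_R=\{z\in H\mid|z|\le R\}$ generates $H$.*
3. *Let $R\ge R_0$, and let $\gamma:B_R\to\mathbf Z$ be a nonzero function with $\gamma(z+z')=\gamma(z)+\gamma(z')$ whenever $z,z',z+z'\in B_R$. Then $\max|\gamma|\ge\lambda R/2$.*

*Proof.* Take a unimodular lattice $H'$ whose nonzero vectors have length at least $\lambda$. By unimodularity there are $x_0,y_0\in H'$ with $\langle x_0,y_0\rangle=1$. Put
$$H=H'\oplus H',\qquad e=(x_0,y_0),\qquad \Gamma\bigl((x,y),(x',y')\bigr)=\langle x,y'\rangle .$$
This gives (1). Since $H$ is self-dual, every nonzero homomorphism $H\to\mathbf Z$ has Euclidean norm at least $\lambda$.

Let $\nu$ be the covering radius of $H$. Fix a basis, and write each vector of $B_{4\nu}$ as a sum of basis vectors and their negatives. Choose $R_0\ge\max\{4\nu,|e|\}$ so that $B_{R_0}$ contains the basis and all the partial sums. Then (2) holds, and a function $\gamma$ as in (3) agrees on $B_{4\nu}$ with a homomorphism $\bar\gamma$.

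If $z\in B_R$ and $|z|>4\nu$, choose $t\in H$ within $\nu$ of $2\nu z/|z|$. Then $|t|\le3\nu$ and $|z-t|<|z|$. By induction on length, $\gamma=\bar\gamma$ on $B_R$.

Finally, regard $\bar\gamma$ as a vector and choose $z\in H$ within $\nu$ of $(R-\nu)\bar\gamma/|\bar\gamma|$. Then $z\in B_R$ and $\gamma(z)\ge(R-2\nu)\lambda\ge\lambda R/2$. ∎

**Blocks.** From now on $C$ denotes absolute constants. Fix a triangulated annulus and a triangulated pair of pants, each with boundary circles of three edges. In the pair of pants, let each boundary circle be a full subcomplex, with no edges joining different boundary circles.

Given $H$ and $R\ge R_0$, we define a finite connected $2$-complex $M=M(H,R)$. For every $z\in B_R$ take a long cylinder made of copies of the annulus. Call the boundary circles of these annuli, coherently oriented, the *holes labeled $z$*.

For each pair $z,z'$ with $z,z',z+z'\in B_R$, attach a pair of pants along holes with these three labels. Orient it so that its boundary is the sum of the first two holes minus the third. Take the cylinders so long that no hole is used twice, and leave one end of the cylinder of $e$ unused. Denote this end by $\partial M$. The vertex degrees of $M$ are bounded by an absolute constant.

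On a hole labeled $z$, assign the values $z,0,0$ to the three oriented edges. These values extend over each annulus and each pair of pants by fixed integral linear formulas. We obtain a cocycle
$$w\in C^1(M;H),\qquad |w(f)|\le CR\ \text{ for every edge } f,\tag{5}$$
whose value on each hole is its label.

Let $s\ge7$ and $s\equiv1\pmod 6$. Subdivide a triangle $\Delta$ regularly into $s^2$ small triangles. Remove the interior of the central one, and glue in $M$ along $\partial M$. Call the result $\Xi(M,s)$. There are two natural maps $\Xi(M,s)\to\Delta$.

The map $\pi$ is the identity outside $M$. It maps $M$ simplicially to the central triangle, sending all vertices outside $\partial M$ to one corner of that triangle.

The simplicial map $\alpha$ sends a vertex $x$ to a vertex of $\Delta$ at which $\pi(x)$ has a largest barycentric coordinate. There are no ties on $\partial\Delta$, since $s$ is odd. The central triangle is the only small triangle whose vertices receive three different labels. So $\alpha$ maps $\partial M$ isomorphically onto $\partial\Delta$, and it is degenerate on every triangle outside $M$.

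**The spaces $X_A$.** Put $S_0=S_1=1$. For $i=1,2,\dots$ choose data $H_i,e_i,\Gamma_i,R_{0,i}$ by Proposition 5.1, with
$$\lambda_i=2i\,S_{i-1}^{\,i}.$$
If $i\ge2$, then choose $s_{i-1}\ge7$, congruent to $1$ modulo $6$, so large that $S_i=s_{i-1}S_{i-1}$ satisfies $S_i\ge iR_{0,i}$. None of these choices depends on $A$.

For $A\subset\mathbf N$ put $R_1=R_{0,1}$, and for $i\ge2$ put
$$R_i=\begin{cases}S_i/i&\text{if }i\in A,\\ S_i^{\,i}&\text{if }i\notin A.\end{cases}$$
With $Q_i=\lambda_iR_i/2$, we have for $i\ge2$
$$Q_i\ge S_iS_{i-1}^{\,i}\ \text{ in all cases},\qquad Q_i\ge S_i^{\,i}\ \text{ if }i\notin A.\tag{6}$$

Let $\Xi_i=\Xi(M(H_i,R_i),s_i)$. Fix an identification of each triangle of $\Xi_i$ with $\Delta$. On the small triangle at the first vertex of $\Delta$, let this identification be the homothety.

Put $K^n_n=\Delta$. For $i<n$, obtain $K^n_i$ from $K^n_{i+1}$ by replacing every triangle with a copy of $\Xi_i$. Identifying $K^n_n$ with that corner triangle of $K^{n+1}_n=\Xi_n$ gives inclusions $K^n_i\subset K^{n+1}_i$. Put $K_i=\bigcup_nK^n_i$.

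Thus $K_i$ is obtained from $K_{i+1}$ by replacing every triangle with $\Xi_i$. The maps $\pi$ and $\alpha$ fit together to give maps $K_i\to K_{i+1}$.

Let $X_A$ be the vertex set of $K_1$ with the edge path metric. Each edge of $K_i$ is a path of length $S_i$ in $K_1$, and each vertex of $K_i$ is a point of $X_A$. A hole in one of the blocks inserted in passing from $K_{i+1}$ to $K_i$ is a *hole of stage $i$*. It is a cycle of length $3S_i$ in $K_1$.

**Proposition 5.2.**

1. *$X_A$ has bounded geometry.*
2. *If $A$ and $A'$ differ by a finite set, then $X_A$ and $X_{A'}$ are coarsely equivalent.*
3. *For $r\le S_i/10$ there is a map $p:X_A\to K_i$ as in (c), with $\epsilon=Cr/S_i$. It fixes the vertices of $K_i$ and maps each subdivided edge of $K_i$ into itself. In particular, $\operatorname{asdim}X_A\le2$.*

*Proof.* (1) A replacement does not change the degree of an old vertex. It also keeps the number of triangles on an edge below an absolute constant. So the degrees of the new vertices are bounded by an absolute constant as well.

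(2) The iterate of $\alpha$ from $K_1$ to $K_i$ is $1$-Lipschitz on vertices. The inclusion of the vertices of $K_i$ is $S_i$-Lipschitz. These maps are coarse inverses, since the complexes $\Xi_1,\dots,\Xi_{i-1}$ are finite and connected. The complex $K_i$ depends only on $A\cap[i,\infty)$.

(3) Let $t_v$ be the barycentric coordinates of the iterate of $\pi$ from $K_1$ to $K_i$. Each changes by at most $1/S_i$ along an edge. Take $p_v$ proportional to $\max\{0,t_v-\frac14\}$. If $x,y$ lie in an $r$-small set and $p_v(y)>0$, then $t_v(x)>0$. So the whole set is mapped into one simplex. The other assertions follow directly from the formula. ∎

For a triangle $\Delta$ of $K_{i+1}$, let $M_\Delta\subset K_i$ be its block. Orient $\Delta$ so that $\alpha(\partial M_\Delta)=\partial\Delta$. Let $o_\Delta$ be the $1$-cochain on $\Delta$, dual to one oriented edge, for which $w(f)=o_\Delta(\alpha f)\,e_i$ on $\partial M_\Delta$.

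Given a homomorphism $g:H_i\to\mathbf Z$ with $g(e_i)=1$, we define a map $\varrho_g$ from the chains of $K_i$ to those of the graph $K^{(1)}_{i+1}$. It is zero in degree two. It equals $\alpha$ on vertices and on edges outside the blocks. On an edge $f$ of $M_\Delta$ it is
$$\varrho_g(f)=\bigl[\alpha f-o_\Delta(\alpha f)\,\partial\Delta\bigr]+g(w(f))\,\partial\Delta .\tag{7}$$
The expression in brackets has norm at most $4$.

**Proposition 5.3.** *The map $\varrho_g$ is a chain map. For every $\Lambda$ we have $d_\Lambda(X_A)=1$.*

*Proof.* On $\partial M_\Delta$ formula (7) reduces to $\alpha$. So $\varrho_g\partial\sigma=\partial\alpha\sigma=0$ for a triangle $\sigma$ outside the blocks. If $\sigma\subset M_\Delta$, then $\alpha\partial\sigma$ is a multiple of $\partial\Delta$, so the bracket vanishes on $\partial\sigma$. The last term vanishes too, because $w$ is a cocycle. Clearly $\partial\varrho_g=\alpha\partial$ on edges.

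We may take $g=\Gamma_i(\,\cdot\,,e_i)$. Then $j\varrho_gu_\#$ is an integral $1$-compression at scale $S_i/10$. Here $u_\#$ comes from Proposition 5.2(3), and $j$ regards an edge of $K_{i+1}$ as a pair of points of $X_A$. Hence $d_\Lambda(X_A)\le1$. Equality holds because $K_1$ is connected and unbounded. ∎

## §6 A counterexample to the asymptotic analog of Bockstein's theorem

**Lemma 6.1.** *If $A\cap B$ is infinite, then $\operatorname{asdim}(X_A\times X_B)\le2$.*

*Proof.* Fix $r$ and take a large $i\in A\cap B$. Mark the complexes belonging to $B$ with primes. The blocks of stage $i$ are the same in both factors. Write $H,e,\Gamma$ for their data, and $R=S_i/i\ge|e|$. Put
$$g=\Gamma(\,\cdot\,,e),\qquad g'=\Gamma(e,\,\cdot\,),\qquad \Theta=\Gamma-g\otimes g' .$$
Since $\Gamma(e,e)=1$, the form $\Theta$ vanishes whenever one of its arguments is $e$. So it descends to $H/\mathbf Ze$.

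Modulo $e$, the cocycle $w$ on a block vanishes on the boundary of the block. It therefore extends by zero to a cocycle on the whole complex. For triangles $\Delta\subset K_{i+1}$ and $\Delta'\subset K'_{i+1}$, applying $\Theta$ to the cross product of two such cocycles gives an integral $2$-cocycle $\Theta_{\Delta,\Delta'}$ on $C_*(K_i)\otimes C_*(K_i')$. On $f\otimes f'$ its value is $\Theta(wf,wf')$ if $f\subset M_\Delta$ and $f'\subset M_{\Delta'}$. All its other values are zero.

Define
$$\kappa=\varrho_g\otimes\varrho_{g'}+\sum_{\Delta,\Delta'}\Theta_{\Delta,\Delta'}(\,\cdot\,)\ \partial\Delta\otimes\partial\Delta' .$$
Each added term is a cocycle times a cycle. So $\kappa$ is an integral chain map to the product of the two graphs, and it vanishes in degrees greater than two.

Let $f\subset M_\Delta$ and $f'\subset M_{\Delta'}$, and expand $\kappa(f\otimes f')$ using (7). The term $g(wf)g'(wf')\,\partial\Delta\otimes\partial\Delta'$ cancels and is replaced by $\Gamma(wf,wf')\,\partial\Delta\otimes\partial\Delta'$. By (5) and Proposition 5.1(1), this has norm at most $CR^2$. Every other term contains at most one of $g,g'$ and has norm at most $C(1+|e|R)$. The latter bound also covers edges outside the blocks. Therefore
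$$\|\kappa_2\|\le CR^2 .$$

Use the maps of Proposition 5.2(3) in both factors. Put
$$\phi=EZ\circ(j\otimes j)\circ\kappa\circ(u_\#\otimes u_\#)\circ AW .$$
This is a tame integral $2$-compression at scale $r$. Let $\psi$ be the degree two part of the same composition with $p_\#\otimes p_\#$ in place of $u_\#\otimes u_\#$.

By (1) these two tensor products are joined by a controlled homotopy. Since $\kappa_2\partial=0$, the difference $\phi_2-\psi$ is a controlled map composed with $\partial$. By (2),
$$\|\psi\|\le CR^2(r/S_i)^2=Cr^2/i^2 .$$
For large $i$ the compression $\phi$ is thus $1$-short. The product has finite asymptotic dimension by Proposition 5.2, so Theorem 3.4(1) applies. ∎

**Lemma 6.2.** *Let $k\ge1$, and suppose that $A_l\cap A_{l'}$ is finite whenever $l\ne l'$. Then $W=X_{A_1}\times\dots\times X_{A_k}$ has $\operatorname{asdim}W\ge k+1$.*

*Proof.* Suppose $\operatorname{asdim}W\le k$. Choose $i_0\ge k$ so that every $i>i_0$ belongs to at most one of the sets $A_l$. By Proposition 3.1 there is an $\epsilon$-short $k$-compression $\phi$ at scale $1$, where
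$$\epsilon\,k!\,3^k<S_{i_0}^{-k}.$$
Let $\rho$ exceed twice the propagation, in degree $k$, of $\phi$ and of a homotopy from $\phi$ to the inclusion. Regard simplicial chains of the complexes $K_1$ as $1$-small chains by ordering their vertices.

*A small nonzero form.* Choose $n$ with $\rho\le S_n/10$. Take a nonzero homomorphism $\chi:H_n\to\mathbf Z_2$ with $\chi(e_n)=0$. In the $l$-th factor choose one block of stage $n$. The cocycle $\chi w$ on this block extends by zero to $K_n$.

Pull it back by $u_\#$ to a cocycle $c_l$ on $\rho$-small tuples. By Proposition 5.2(3), $u_\#$ takes a subdivided hole of stage $n$ to the same hole in $K_n$. Since the labels generate $H_n$, the cocycle $c_l$ is nonzero on some hole.

Let $c$ be the cross product of $c_1,\dots,c_k$, and let $\tilde c$ be its lift with values in $\{0,1\}$. For simplicial $1$-cycles $z_l$ in the factors, put
$$\gamma(z_1,\dots,z_k)=\tilde c\bigl(\phi(z_1\times\dots\times z_k)\bigr),$$
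where $\times$ is the shuffle product. This is an integral multilinear form. It has three properties.

- It vanishes if one argument is the boundary of a triangle of $K_1$, because $\phi_k\partial=0$.
- Modulo two it equals $c_1(z_1)\cdots c_k(z_k)$, because $\phi$ is homotopic to the inclusion within scale $\rho$. So it is nonzero on some tuple of holes.
- If $z_l$ is a hole of stage $i_l$, then shortness gives
$$|\gamma(z_1,\dots,z_k)|\le\epsilon\,k!\prod_l3S_{i_l}<S_{i_0}^{-k}\prod_lS_{i_l}.\tag{8}$$

*The contradiction.* Among tuples of holes on which $\gamma$ is nonzero, choose one for which $i_1+\dots+i_k$ is minimal. Put $i=\max_li_l$. Since $\gamma$ is integral, (8) shows that $i>i_0$.

Fix any $l$ with $i_l=i$, and regard $\gamma$ as a function of its $l$-th argument. By minimality it vanishes on all holes of stages less than $i$. The boundary of a triangle of $K_{t+1}$ is a sum of boundaries of triangles of $K_t$ and one hole of stage $t$. By induction, our function vanishes on the boundary of every triangle of $K_i$.

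In the block containing $z_l$, its value on a hole therefore depends only on the label, and it is additive in the labels. It is not identically zero there. By Proposition 5.1(3), it has absolute value at least $Q_i$ on some hole of that block, where $Q_i$ refers to the set $A_l$. Now (8) gives
$$Q_i<\prod_{t=1}^kS_{i_t}.\tag{9}$$

If only one index $l$ has $i_l=i$, the right side of (9) is at most $S_iS_{i-1}^{k-1}$. If there are at least two such indices, we can choose $l$ with $i\notin A_l$, and the right side is at most $S_i^k$. Since $i>k$, both cases contradict (6). ∎

**Theorem 6.3.** *For all $A_1,\dots,A_k\subset\mathbf N$,*
$$\operatorname{asdim}(X_{A_1}\times\dots\times X_{A_k})=\begin{cases}k+1&\text{if }A_l\cap A_{l'}\text{ is finite for all }l\ne l',\\ k&\text{otherwise.}\end{cases}$$
*In particular, $\operatorname{asdim}X_A=2$ for every $A$, and $\operatorname{asdim}(X_A\times X_A)=2$ for every infinite $A$.*

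*Proof.* By Propositions 2.3, 4.1 and 5.3, a product of $k$ of these spaces has $d=k$. By Theorem 3.4 its asymptotic dimension is $k$ or $k+1$. The first case of the formula is Lemma 6.2.

In the second case we may assume that $A_1\cap A_2$ is infinite. Then $Y=X_{A_1}\times X_{A_2}$ has asymptotic dimension two, by Lemma 6.1. Apply Theorem 4.2(3) to $Y$ and the product of the remaining factors. ∎

**Corollary 6.4.** *For $n\ge2$, the possible values of $\operatorname{asdim}(X\times X)$ among spaces of bounded geometry with $\operatorname{asdim}X=n$ are exactly $2n-2$, $2n-1$ and $2n$.*

*Proof.* Theorems 3.4 and 4.2 give $\operatorname{asdim}(X\times X)\ge2d(X)\ge2n-2$. The value $2n-2$ is attained by $X_{A_1}\times\dots\times X_{A_{n-1}}$, where the sets $A_l$ are infinite and disjoint. The values $2n-1$ and $2n$ are attained by $X_\emptyset^{\,n-1}$ and $\mathbf Z^n$. ∎

We give the set $2^{\mathbf N}$ of subsets of $\mathbf N$ its product topology.

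**Theorem 6.5.** *Let $I_1,I_2,\dots$ be coarse invariants with values in $\mathbf R\cup\{\infty\}$. Suppose that each function $A\mapsto I_n(X_A)$ is Borel, or merely Baire measurable. Then there are spaces $X,Y$ of bounded geometry such that $I_n(X)=I_n(Y)$ for all $n$, while*
$$\operatorname{asdim}(X\times X)=\operatorname{asdim}(Y\times Y)=2,\qquad \operatorname{asdim}(X\times Y)=3 .$$
*This applies to $I_n(X)=\operatorname{asdim}(X\times T_n)$, for any sequence of test spaces $T_n$ of bounded geometry.*

*Proof.* By Proposition 5.2(2), each function $A\mapsto I_n(X_A)$ is invariant under finite changes of $A$. By the topological zero–one law [Ke, 8.47], a Baire measurable function with this property is constant on a comeager set. So all these functions are constant on one comeager set $\mathcal G$.

Complementation is a homeomorphism of $2^{\mathbf N}$. Hence there is a set $A$ such that $A$ and $\mathbf N\setminus A$ are infinite and both belong to $\mathcal G$. Take $X=X_A$ and $Y=X_{\mathbf N\setminus A}$, and apply Theorem 6.3.

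It remains to check that $A\mapsto\operatorname{asdim}(X_A\times T)$ is Borel for a fixed space $T$. Use the common corner of the complexes $K^n_1$ as a base point of $X_A$. Its barycentric coordinate in $K_n$ changes by at most $1/S_n$ along an edge of $K_1$. So every ball of radius less than $S_n$ about the base point lies in $K^n_1$. Consequently each ball about the base point, as a metric space, depends on only finitely many coordinates of $A$.

By compactness, $\operatorname{asdim}(X_A\times T)\le m$ holds if and only if the following is true. For every integer $r$ there is an integer $D$ such that every ball about a base point of the product has a cover by $D$-small sets, with each $r$-small set meeting at most $m+1$ of them. This is a Borel condition on $A$. ∎

## References

[BD] G. Bell and A. Dranishnikov, *Asymptotic dimension*, Topology Appl. 155 (2008), 1265–1296.

[Bo] M. F. Bockstein, *Homological invariants of topological spaces I, II*, Trudy Moskov. Mat. Obshch. 5 (1956) and 6 (1957).

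[BL] S. Buyalo and N. Lebedeva, *Dimensions of locally and asymptotically self-similar spaces*, St. Petersburg Math. J. 19 (2008), 45–65.

[Dr1] A. Dranishnikov, *Cohomological approach to asymptotic dimension*, Geom. Dedicata 141 (2009), 59–86; arXiv:math/0608215.

[Dr2] A. Dranishnikov, *Cohomological dimension theory of compact metric spaces*, arXiv:math/0501523.

[DS] A. Dranishnikov and J. Smith, *On asymptotic Assouad–Nagata dimension*, Topology Appl. 154 (2007), 934–952.

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

[KK] M. Kapovich and B. Kleiner, *Coarse Alexander duality and duality groups*, J. Differential Geom. 69 (2005), 279–352.

[Ke] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[Le] N. Lebedeva, *Dimensions of products of hyperbolic spaces*, St. Petersburg Math. J. 19 (2008), 107–124.

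[Ma] A. Margolis, *Coarse homological invariants of metric spaces*, preprint, 2024.

[MH] J. Milnor and D. Husemoller, *Symmetric Bilinear Forms*, Springer, 1973.
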